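\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\dist}{\mathrm{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\title{Tolerant Testing on the Line with Polynomial Dependence on the Accuracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sortedness, the Lipschitz property and convexity of an $n$-element list can be tested with $O(\log n/\eps)$ queries, even when a constant fraction of the entries is erased. Coping with entries that are wrong rather than erased amounts to estimating the distance to the property, and this is much less understood. For sortedness, it is the problem of estimating the length of the longest increasing subsequence (LIS) within $\eps n$. The algorithm of Saks and Seshadhri for this problem takes time $(1/\eps)^{O(1/\eps)}\operatorname{polylog} n$, which is no longer sublinear at $\eps=1/\log n$.

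We show that the dependence on $1/\eps$ can be made polynomial at the cost of an arbitrarily small power of $n$. For every $\gamma>0$, we estimate the LIS within $\eps n$ using $n^{\gamma}\cdot\operatorname{poly}(1/\eps)$ nonadaptive queries and time. In particular, additive error $n^{1-\Omega(1)}$ is achievable in strongly sublinear time. The algorithm solves a general problem: it estimates the weight of the heaviest chain in a layered partial order. Hence the same bound holds for the distance to convexity and to every bounded derivative property, with any pattern of erasures. It also holds for the distance to the language of any oblivious read-once branching program, with polynomial dependence on the width. Finally, we show that a factor $n^{\Omega(1)}$ is necessary for every nonadaptive algorithm whose dependence on $1/\eps$ is polynomial.
\end{abstract}

\section{Introduction}

We study how accurately a sublinear-time algorithm can measure the distance of a list to a property. The input is a function $f$ on $[n]=\{1,\dots,n\}$, given by an oracle. A property tester only has to tell functions that have the property from functions that are $\eps$-far from it. Two strengthenings of this task address imperfect data. In the \emph{erasure-resilient} model of Dixit, Raskhodnikova, Thakurta and Varma~\cite{DRTV}, an adversary hides an $\alpha$ fraction of the values. In the \emph{tolerant} model of Parnas, Ron and Rubinfeld~\cite{PRR06}, some values are wrong, and the task is equivalent to estimating the distance to the property.

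On the line, erasures are cheap. Dixit et al.\ test monotonicity, all bounded derivative properties and convexity with $O(\frac{\log n}{\eps(1-\alpha)})$ queries, so their testers remain sublinear when $\eps$ is polynomially small in $n$. They ask whether errors are harder than erasures, and the known algorithms leave an exponential gap. The best tolerant tester for monotonicity~\cite{SS17} is exponential in $1/\eps$. For convexity, we know only of a constant-factor approximation to the distance~\cite{FR}.

In this work, we remove the exponential dependence for all of these properties. We estimate the distance within $\eps n$ using $n^\gamma\cdot\operatorname{poly}(1/\eps)$ nonadaptive queries, for every constant $\gamma>0$.

\subsection{The Model}

Our algorithm is stated for the following abstraction of a dynamic program on the line.

\begin{definition}[Layered poset]
A \emph{layered poset} of length $n$ and breadth $s$ has node set $[n]\times[s]$. The \emph{position} $\pos(z)$ of a node $z$ is its first coordinate. The input consists of weights $w(z)\in[0,1]$ and a strict partial order $\prec$ such that $y\prec z$ implies $\pos(y)<\pos(z)$. Querying a set of nodes reveals their weights and the order relations among them. The \emph{weight} of a chain is the sum of the weights of its nodes.
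\end{definition}

Positions with fewer than $s$ nodes can be padded with isolated nodes of weight $0$. An algorithm is \emph{nonadaptive} if it chooses all its queries before seeing any answer.

\subsection{Properties We Consider}

Let $\cP$ be a nonempty property of functions on $[n]$. Let $f$ be a function, some of whose values may be erased, and let $\cN$ be the set of nonerased points. A set $S\subseteq\cN$ is \emph{consistent} if some function in $\cP$ agrees with $f$ on $S$. The number of nonerased values that must be changed to satisfy $\cP$ is
\[
\dist(f,\cP)=|\cN|-\max\{|S| : S\text{ is consistent}\}.
\]

\begin{definition}[$k$-determined property]
A property is \emph{$k$-determined} if, for every $f$, a set $S$ is consistent whenever each subset formed by at most $k$ successive elements of $S$ is consistent.
\end{definition}

\subparagraph*{Monotonicity}
Monotonicity is $2$-determined, and a largest consistent set is a longest increasing (that is, nondecreasing) subsequence. Erg\"un et al.~\cite{EKK} gave a tester with $O(\log n/\eps)$ queries. The distance was approximated within a factor of $2+o(1)$ in~\cite{PRR06,ACCL}. Saks and Seshadhri~\cite{SS17} obtained additive error $\eps n$ with an adaptive algorithm running in time $(1/\eps)^{O(1/\eps)}\operatorname{polylog} n$. This is sublinear only for $\eps=\Omega(\log\log n/\log n)$.

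Later work~\cite{RSSS,MS21,NV21,ANSS} handles an LIS of length $\lambda n$ for much smaller $\lambda$, but with an approximation factor that grows with $1/\lambda$. The best such factor is $\lambda^{-o(1)}$, achieved in time $n^{o(1)}/\lambda$ by Andoni, Nosatzki, Sinha and Stein~\cite{ANSS}. Newman and Varma~\cite{NV21} achieve additive error $\eps n$ with $\tilde O(r/\eps^3)$ nonadaptive queries when $f$ takes $r$ distinct values. They also prove that nonadaptive algorithms need $(\log n)^{\Omega(\log(1/\eps))}$ queries for constant $\eps$.

\subparagraph*{Bounded derivative properties}
Such a property~\cite{CDJS} requires $l(i)\le f(i+1)-f(i)\le u(i)$ for given functions $l$ and $u$. The Lipschitz property is the main example. These properties are $2$-determined, since the values between successive elements of $S$ can be filled in independently.

\subparagraph*{Convexity}
Convexity, first tested in~\cite{PRR03}, is $3$-determined: if the slopes between successive elements of $S$ are nondecreasing, then linear interpolation gives a convex function. Fattal and Ron~\cite{FR} approximate the distance to convexity within a constant factor.

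\subparagraph*{Branching programs}
An oblivious read-once branching program of width $W$ reads $n$ bits in a fixed order and has at most $W$ states in each layer. The program is known to the algorithm. Newman~\cite{New02} gave a (nontolerant) tester for membership in its language. The query complexity of that tester is independent of $n$ but exponential in $W$.

\subsection{Our Results}

\subparagraph*{Heaviest chains}
Our main theorem is proved in Sections~\ref{sec:lens}--\ref{sec:analysis}.

\begin{theorem}[Estimator for the heaviest chain]\label{thm:main}
For every $\gamma\in(0,1/2]$, there are $C=O(\gamma^{-3}\log(1/\gamma))$ and a nonadaptive algorithm with the following guarantee. Given $\eps\in(0,1)$ and query access to a layered poset of length $n$ and breadth $s$, it estimates the maximum weight of a chain within $\eps n$ with probability at least $2/3$. Its query complexity and its running time, counting arithmetic operations and comparisons at unit cost, are at most $n^{\gamma}(2s/\eps)^{C}$.
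\end{theorem}

\subparagraph*{Tolerant testers}
In Section~\ref{sec:app}, we derive two consequences.

\begin{theorem}[Distance estimator on the line]\label{thm:line}
Fix $k\ge2$ and $\gamma>0$. For every $k$-determined property $\cP$, a nonadaptive algorithm estimates $\dist(f,\cP)$ within $\eps n$, with probability at least $2/3$, using $n^\gamma\cdot\operatorname{poly}(1/\eps)$ queries. It works for every pattern of erasures. In particular, this holds for monotonicity, all bounded derivative properties, and convexity.
\end{theorem}

Thus, for every $\gamma>0$ there is $\delta>0$ such that the LIS can be estimated within $n^{1-\delta}$ in time $O(n^{\gamma})$. Letting $\gamma$ tend to $0$ slowly in Theorem~\ref{thm:main} gives time $n^{o(1)}$ for every $\eps=n^{-o(1)}$. For constant $\eps$, the adaptive algorithm of~\cite{SS17} remains faster.

\begin{theorem}[Distance estimator for branching programs]\label{thm:bp}
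Fix $\gamma>0$. For every oblivious read-once branching program of width $W$ with a nonempty language, a nonadaptive algorithm estimates the Hamming distance of an $n$-bit string to the language within $\eps n$, with probability at least $2/3$, using $n^\gamma\cdot\operatorname{poly}(W/\eps)$ queries. The program may be nondeterministic.
\end{theorem}

This bound is strongly sublinear up to width $n^{\Omega(1)}$.

\subparagraph*{The power of $n$ is necessary}
The form of our bound cannot be improved by nonadaptive algorithms. In Section~\ref{sec:lb}, we show this by adapting the lower bound of~\cite{NV21} to polynomially small $\eps$.

\begin{theorem}[Nonadaptive lower bound]\label{thm:lb}
For every $C\ge1$, there is $\gamma=2^{-O(C)}$ such that the following holds. If a nonadaptive algorithm estimates the LIS within $\eps n$, with probability at least $2/3$, using at most $g(n)\cdot\eps^{-C}$ queries for all $\eps\in(0,1)$, then $g(n)\ge n^{\gamma}$ for all sufficiently large powers of two $n$.
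\end{theorem}

\subparagraph*{Techniques}
Our starting point is a dichotomy of Saks and Seshadhri~\cite{SS17}. Either an instance can be split safely, or a dynamic program on a grid improves the accuracy of a weaker estimator. Their recursion makes progress by discarding input points. We instead count the nodes that lie on \emph{nearly optimal} chains; we call this set the \emph{lens}. The error is charged to the size of the lens, and the dichotomy becomes the following.

If the lens contains competing chains, or is unevenly spread, then cutting the instance along an optimal chain makes the subproblems easier by a constant factor. We can then afford to solve all of them with a weaker estimator. Otherwise, a random node of the lens is usually a good place to cut, and the optimum is almost a sum over $K$ subproblems. We solve all of these with the weaker estimator and only $O(1)$ random ones at full strength, as in multilevel Monte Carlo~\cite{Giles}. The exponent $\gamma$ is roughly the ratio of the logarithm of the cost of this step to $\log K$. Subsampling a dynamic program at many scales also underlies algorithms for edit distance~\cite{AKO,MR26}.

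Two further ideas make the bound polynomial. First, the threshold $c$ of the dichotomy is both the gain in the first case and the fraction of bad cuts in the second. A loss of order $c$ at each scale would cancel all the savings. We \emph{clip} the sampled corrections, which reduces the loss to $O(c^{3/2})$. Second, a union bound over all subproblems would cost a logarithmic factor at each level of the recursion, and the total would be superpolynomial. We avoid it by cutting at a few nodes sampled from the lens. Many candidates are used only for pieces that are correspondingly short and easy.

\section{Lenses and Sketches}\label{sec:lens}

Add a least node at position $0$ and a greatest node at position $n+1$. The \emph{distance} between two nodes is the difference of their positions.

A \emph{box} is a pair $B=(p,q)$ with $p\prec q$. Its \emph{length} is $|B|=\pos(q)-\pos(p)$, and its \emph{nodes} are all $z$ with $p\prec z\prec q$. Let $V(B)=V(p,q)$ be the maximum weight of a chain of nodes of $B$. Note that $V(B)<|B|$.

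A \emph{route} of $B$ is a chain $p=z_0\prec z_1\prec\dots\prec z_m=q$. Its \emph{pieces} are the boxes $(z_{i-1},z_i)$, and its \emph{inner weight} is $\sum_{0<i<m}w(z_i)$. Its \emph{regret} is $V(B)$ minus the inner weight and minus the sum of $V(B')$ over the pieces $B'$. The regret is nonnegative. The regret of a node $z$ of $B$ is the regret of the route $p\prec z\prec q$.

\begin{definition}[Lens]
The \emph{lens} $\Lambda(B,r)$ is the set of nodes of $B$ with regret at most $r$.
\end{definition}

The nodes of an optimal chain have regret $0$, so $V(B)\le|\Lambda(B,0)|$. If $B'$ is a piece of a route with regret at most $\rho$, then inserting a node of $B'$ into the route shows that
\begin{equation}\label{eq:nest}
\Lambda(B',r)\subseteq\Lambda(B,r+\rho).
\end{equation}

\begin{definition}[Easy box]
A box $B$ is \emph{$L$-easy for error $e$} if
\[
|\Lambda(B,4r)|\le M\cdot(r/e)^{3/2}\quad\text{for all } r\ge e,\qquad\text{where } M=Le^2/|B|.
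\]
We call $L$ the \emph{level}. A number $v\ge0$ is an \emph{$L$-correct} answer for $(B,e)$ if $v\le V(B)$ and, in addition, $v\ge V(B)-e$ in the case that $B$ is $L$-easy for error $e$.
\end{definition}

The growth condition is reminiscent of localized complexities in learning theory~\cite{BBM}. A correct answer never overestimates, even if the box is not easy.

The answer $0$ is $L$-correct if $e\ge|B|$. It is also $L$-correct if $e\le|B|/L$, since in that case easiness gives $V(B)\le M\le e$. In particular, it is always correct when $L\le1$.

A \emph{window} is an interval $I=(a2^j,(a+2)2^j]$ with integers $a,j\ge0$. The \emph{host} of $B=(p,q)$ is the window in which $j$ is minimal with $2^j\ge|B|$ and $a=\lfloor\pos(p)/2^j\rfloor$. It contains $(\pos(p),\pos(q)]$, and $2|B|\le|I|<4|B|$. The next lemma says that one query set serves all boxes with the same host.

\begin{lemma}[Sketches]\label{lem:sketch}
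For every $\gamma\in(0,1/2]$, there is $C=O(\gamma^{-3}\log(1/\gamma))$ with the following property. For every window $I$ and level $L>1$, there is a random seed, called an \emph{$(I,L)$-sketch}, that determines a query set of expected size at most $s\,|I|^\gamma(2L)^C$. For every fixed box $B=(p,q)$ with host $I$ and every fixed $e>0$, the procedure $\textsc{Estimate}(B,e)$ inspects only $p$, $q$ and this query set. It returns an $L$-correct answer with probability at least $9/10$.
\end{lemma}

The box formed by the least and the greatest node has at most $sn$ nodes, so it is $(2s/\eps^2)$-easy for error $\eps n$. We stop if the query set is ten times larger than the bound on its expectation. Lemma~\ref{lem:sketch} then gives the query bound of Theorem~\ref{thm:main}, after multiplying $C$ by a constant. The running time is discussed in Section~\ref{sec:cost}.

An \emph{oracle} on $I$ of level $L$ and failure probability $\delta$ consists of $O(\log(1/\delta))$ independent $(I,L)$-sketches and returns the median of their answers. The correct answers form an interval, so each fixed call is correct with probability at least $1-\delta$. An oracle of level at most $1$ makes no queries and returns $0$.

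\section{The Estimator}\label{sec:alg}

Let $c>0$ be a small constant and let $K\ge c^{-10}$ be an odd integer. Both are chosen in Section~\ref{sec:cost}, and they depend only on $\gamma$. All constants hidden in $O(\cdot)$ are absolute. For $j\ge0$, define
\[
h_j=K^{-16^j},\qquad \theta_j=(1-c)^{16^{j-1}},\qquad \xi=Ac^{3/2},\qquad \phi=\sqrt c\,h_0 .
\]
Here $A$ is a large absolute constant, and $c$ is small enough that $\xi\le c$. We have $\theta_j=h_j^\beta$, where
\[
\beta=\frac{\ln(1/(1-c))}{16\ln K}\le\frac1{1000}.
\]
Let $t_j$ be the least power of $1+h_0$ that is at least $\theta_j^{-3}$. Let $J$ be the least $j\ge1$ with $\theta_jL\le1$.

\subsection{The Sketch}

If $|I|\le100K$, the sketch queries all nodes with positions in $I$. Otherwise, it has the following independent components.

\begin{itemize}
\item For each $j\in\{0,\dots,J\}$, every node with position in $I$ gets a uniformly random \emph{$j$-label} in $[0,1]$. The nodes whose $j$-label is at most $4Lh_j^{-4}/|I|$ are queried.
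\item For each $j\in\{0,\dots,J\}$ and each window $I'$ that meets $I$ and satisfies $h_j^2|I|/2\le|I'|\le|I|$, there are a \emph{$j$-test oracle} and a \emph{$j$-value oracle} on $I'$. Both have level $\theta_jL$ and failure probability $h_j^{20}$. All their queries are made.
\item For each window $I'$ that meets $I$ and satisfies $|I|/(2K)\le|I'|\le6|I|/K$, there is a \emph{strong oracle} on $I'$, of level $(1+\xi)L$ and failure probability $h_0^{20}$.
\item There are $\lceil100c^{-4}\rceil$ uniformly random \emph{probe positions} in $I$. The queries of a strong oracle are made only if its window contains a probe position.
\end{itemize}

The recursion is well founded. Each step either shrinks the window by a constant factor, or does not enlarge it and multiplies the level by at most $\theta_0<1$.

\subsection{The Procedure}

If $|I|\le100K$, then $\textsc{Estimate}(B,e)$ returns $V(B)$. Otherwise, it returns $0$ unless $|B|/L<e<|B|$. In the remaining case, the quantity $M=Le^2/|B|$ satisfies
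\begin{equation}\label{eq:range}
|B|/L<M<Le\qquad\text{and}\qquad |B|<Le,
\end{equation}
and the procedure runs Algorithm~\ref{alg:est}.

\subparagraph*{Units}
In Algorithm~\ref{alg:est} and in Section~\ref{sec:analysis}, lengths and distances are measured in units of $|B|$. Weights, regrets and errors are measured in units of $e$. The \emph{mass} of a set of nodes is its cardinality divided by $M$. So the target error is $1$, and easiness of $B$ says that $\Lambda(B,4r)$ has mass at most $r^{3/2}$ for all $r\ge1$. We cut the interval $(\pos(p),\pos(q)]$ into $K$ \emph{columns} of length $h_0$ and put $m=(K+1)/2$.

\begin{algorithm}[t]
\caption{$\textsc{Estimate}(B,e)$ for $B=(p,q)$, main case}\label{alg:est}
\begin{algorithmic}[1]
\State Let $T_i(B')$ be the answer of the $i$-test oracle on the host of $B'$, for error $t_i$. A node $z$ of $B$ is \emph{$j$-eligible} if it is at distance at least $h_j^2$ from both $p$ and $q$. It is a \emph{$j$-survivor} if, in addition,
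\[
T_i(p,z)+w(z)+T_i(z,q)\ \ge\ T_i(p,q)-3t_i\qquad\text{for all } i\in\{j,\dots,J\}.
\]
\State For $j=0,\dots,J$, let $Z_j$ be the set of $j$-survivors whose $j$-label is at most $h_j^{-4}/M$. If $Z_j$ has more than $h_j^{-6}$ nodes, \emph{reset} it to $\emptyset$.
\State For each $j$ and each box $B'$ of length at least $h_j^2$ with both ends in $\{p,q\}\cup Z_0\cup\dots\cup Z_j$, call the $j$-value oracle on $B'$ with every error in $[h_j^3,3]$ that is a power of $1+h_0$. Let $E_j(B')$ be the largest answer. Let $E(B')=\max_jE_j(B')$, and set $E(B')=0$ if no $E_j(B')$ is defined.\label{step:value}
\State Let $R_1$ be the maximum of $(\text{inner weight})+\sum_{\text{pieces }B'}E(B')$ over all routes whose inner nodes lie in $\bigcup_jZ_j$.
\State Define the \emph{guides}: $g_0=p$, $g_m=q$, and for $0<i<m$, $g_i$ is the node of $Z_0$ in column $2i$ with the smallest $0$-label, if there is one. Call $B_i=(g_{i-1},g_i)$ a \emph{link} if both guides exist and $g_{i-1}\prec g_i$.
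\State For a link $B_i$, define $E_+(B_i)$ like $E_0(B_i)$, but with the strong oracle. Its \emph{correction} is
\[
d_i=\min\{\phi,\ \max\{0,\ E_+(B_i)-E_0(B_i)\}\}.
\]
Give a position in $(\pos(g_{i-1}),\pos(g_i)]$ the score $d_i|I|/|B_i|$, and give the positions outside all links the score $0$. Let $\hat d$ be the average score of the probe positions.\label{step:strong}
\State Let $R_2$ be the maximum, over all routes through guides, of
\[
(\text{inner weight})+\sum_{\text{pieces }B'}E_0(B')-\phi\cdot(m-\text{number of pieces that are links})+\hat d-c^2 .
\]
\State \Return $\max\{R_1,R_2\}$.
\end{algorithmic}
\end{algorithm}

The sketch contains everything the algorithm needs. By~\eqref{eq:range}, $h_j^{-4}/M\le4Lh_j^{-4}/|I|$, so every node with a small enough label is queried, and tests are run only on such nodes. The length of a link is between $h_0$ and $3h_0$, so its host has a strong oracle. The correction $d_i$ is computed only if the link contains a probe position. In the analysis, we regard the tests as defined for all eligible nodes and the corrections as defined for all links.

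\subsection{Query Complexity and Running Time}\label{sec:cost}

Let $Q(\ell,L)$ be the largest expected number of queries of an $(I,L)$-sketch with $|I|\le\ell$. There are $O(h_j^{-2})$ windows with $j$-oracles, and each probe position lies in $O(1)$ windows with strong oracles. Hence, for an absolute constant $A_1$,
\[
Q(\ell,L)\le A_1\Big(sLh_J^{-4}+\sum_{j=0}^Jh_j^{-3}\,Q(\ell,\theta_jL)+c^{-4}\ln K\cdot Q\big(6\ell/K,(1+\xi)L\big)\Big).
\]
Put $C=70/\beta$. We show by induction on the recursion that $Q(\ell,L)\le\bar Q:=sK^{70}\ell^\gamma L^C$. This is clear for $\ell\le100K$. Otherwise, we bound each of the three terms by $\bar Q/3$.

\begin{itemize}
\item If $J=1$, then $h_J^{-4}=K^{64}$. If $J>1$, then $h_{J-1}^\beta>1/L$, so $h_J^{-4}<L^{64/\beta}$. This bounds the first term.
\item Since $\theta_j^C=h_j^{70}$, the second term is at most $A_1\sum_jh_j^{67}\,\bar Q$.
\item We have $\xi C\le1120A\sqrt c\ln K$. Choose $c=\Theta(\gamma^2)$ so that $(1+\xi)^C\le K^{\gamma/2}$. The third term is then at most $6A_1c^{-4}\ln K\cdot K^{-\gamma/2}\,\bar Q$, which is at most $\bar Q/3$ for a suitable $K=(1/\gamma)^{\Theta(1/\gamma)}$.
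\end{itemize}

With these choices, $C=O(c^{-1}\log K)=O(\gamma^{-3}\log(1/\gamma))$ and $K^{70}\le2^C$. This proves the bound on the size of the query set in Lemma~\ref{lem:sketch}.

To bound the running time, let $\bar Q$ refer to the top-level sketch. The number of sketches that are used satisfies the same recurrence, so it is at most $\bar Q$. Nodes with small labels can be generated directly, without listing the others. The ends of every box in the recursion are queried nodes or the two added nodes. Every error parameter is the initial one times a power of $1+h_0$, and only $O(K\log(4L))$ of these are nontrivial for an $(I,L)$-sketch. So there are $\bar Q^{O(1)}$ distinct calls, and we store their answers. Each call takes time $\bar Q^{O(1)}$, because $R_1$ and $R_2$ are longest path computations. The exponents are absolute constants, so dividing $\gamma$ by a constant gives the running time in Theorem~\ref{thm:main}.

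\section{Analysis}\label{sec:analysis}

We now prove the correctness statement of Lemma~\ref{lem:sketch} by induction on the recursion. Fix $B$ and $e$ for which Algorithm~\ref{alg:est} is run.

\subsection{The Estimator Does Not Overestimate}

Let $\cE$ be the event that all calls in Steps~\ref{step:value} and~\ref{step:strong}, for all links, are correct for their levels, and that $|\hat d-\sum_id_i|\le c^2$.

\begin{lemma}\label{lem:sound}
The event $\cE$ has probability at least $0.98$. If it occurs, the output lies in $[0,V(B)]$.
\end{lemma}

\begin{proof}
The sets $Z_j$ are independent of the value oracles and the strong oracles. Because of the resets, there are at most $h_j^{-15}$ calls to $j$-value oracles and at most $h_0^{-15}$ calls to strong oracles. So all of these calls are correct with probability $1-O(h_0)$. The score of a random position has mean $\sum_id_i$ and lies between $0$ and $4\phi/h_0\le1$. By Chebyshev's inequality, $\hat d$ is within $c^2$ of its mean with probability at least $0.99$.

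Assume $\cE$. Then $E(B')\le V(B')$ for all $B'$, so $0\le R_1\le V(B)$. Now fix a route through guides. Each correction is at most $\phi$, so the last three terms in the definition of $R_2$ add up to at most the sum of $d_i$ over the links on this route. Since $E_0(B_i)+d_i\le V(B_i)$ for every link, $R_2\le V(B)$.
\end{proof}

From now on, we assume that $B$ is $L$-easy for error $e$. It remains to show that the output is likely to be at least $V(B)-1$.

\subsection{Errors on Pieces}

Unwinding the units, a box $B'$ of length $\ell$ is $\theta L$-easy for error $t$ if and only if
\begin{equation}\label{eq:easy}
\text{the mass of }\Lambda(B',4r)\text{ is at most }\theta\,t^{1/2}r^{3/2}/\ell\quad\text{for all } r\ge t.
\end{equation}

\begin{lemma}\label{lem:piece}
Assume $\cE$. Let $B'$ be a piece of a route of $B$ with regret at most $1$, and suppose that $E_j(B')$ is defined. Let $\ell$ be the length of $B'$, let $0<r_0\le1/2$, and let $\mu$ be the mass of $\Lambda(B',4r_0)$. If
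\[
\tau:=\sqrt{\frac{\ell\mu}{\theta_j}}+\frac{8\ell^2}{\theta_j^2r_0^3}+h_j^3
\]
is at most $2$, then $V(B')-E_j(B')\le(1+h_0)\tau$. For a link, the same holds for $E_+$, with $1+\xi$ in place of $\theta_j$ and $h_0$ in place of $h_j$.

Moreover, the values $\mu$ of the pieces of one such route add up to at most $1$, even if $r_0$ depends on the piece.
\end{lemma}

\begin{proof}
The oracle is called with some error $t\in[\tau,(1+h_0)\tau]$, so it suffices to verify~\eqref{eq:easy} with $\theta=\theta_j$. For $t\le r\le r_0$, the mass is at most $\mu\le\theta t^2/\ell\le\theta t^{1/2}r^{3/2}/\ell$. For $r\ge r_0$, by~\eqref{eq:nest} and the easiness of $B$, the mass is at most $(r+1)^{3/2}\le(2r/r_0)^{3/2}$. This is small enough, because $t\ge8\ell^2/(\theta^2r_0^3)$. The proof for $E_+$ is identical. Finally, by~\eqref{eq:nest}, the sets $\Lambda(B',4r_0)$ are disjoint subsets of $\Lambda(B,4)$, which has mass at most $1$.
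\end{proof}

\subsection{The Survivors Approximate the Lens}

\begin{lemma}\label{lem:filter}
With probability $1-O(h_0)$ over the test oracles, the following hold for all $j\le J$.
\begin{enumerate}
\item[(a)] The $j$-eligible nodes of $\Lambda(B,h_0)$ that are not $j$-survivors have mass at most $h_j^4$.
\item[(b)] The $j$-survivors outside $\Lambda(B,4t_j)$ have mass at most $h_j^4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z\in\Lambda(B,h_0)$, and let $B'$ be one of $B$, $(p,z)$ and $(z,q)$. For $r\ge1$, by~\eqref{eq:nest}, the mass of $\Lambda(B',4r)$ is at most $(1+h_0)^{3/2}r^{3/2}$. Since $\theta_it_i^{1/2}\ge\theta_0^{-1/2}\ge(1+h_0)^{3/2}$, condition~\eqref{eq:easy} shows that $B'$ is $\theta_iL$-easy for error $t_i$.

Suppose that the three calls in the $i$th test of $z$ are correct. Then the left side of the test is at least $V(B)-h_0-2t_i$, and the right side is at most $V(B)-3t_i$. So $z$ passes. The set $\Lambda(B,h_0)$ has mass at most $1$. Hence the expected mass in (a) is at most $\sum_{i\ge j}3h_i^{20}\le4h_j^{20}$.

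Next, let $z$ have regret more than $4t_i$, and again suppose that the three calls are correct. Then the left side of the $i$th test is less than $V(B)-4t_i$, and the right side is at least $V(B)-4t_i$. So $z$ fails. By~\eqref{eq:range}, every regret is at most $L\le t_J$. The nodes with regret in $(4t_i,4t_{i+1}]$ have mass at most $t_{i+1}^{3/2}\le2h_i^{-72\beta}\le1/h_i$. Hence the expected mass in (b) is at most $\sum_{i\ge j}3h_i^{19}\le4h_j^{19}$.

The lemma follows from Markov's inequality and a union bound over $j$.
\end{proof}

Fix test oracles that satisfy (a) and (b). The survivors are now fixed, and the labels are still independent and uniform. The $j$-survivors have mass at most $t_j^{3/2}+h_j^4\le1/h_j$, so the expected size of $Z_j$ is at most $h_j^{-5}$. Therefore, with probability $1-O(h_0)$, no set $Z_j$ is reset. We will also use the following fact.
\begin{itemize}
\item[($*$)] Consider a set of $j$-survivors of mass at least $h_j^3/2$, chosen independently of the $j$-labels. With probability at least $1-\exp(-1/(2h_j))$, it contains a node whose $j$-label is at most $h_j^{-4}/M$.
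\end{itemize}

\subsection{The Dichotomy}

For a route $P$ of $B$ and nodes $a\prec b$ on $P$, let $w_P(a,b)$ be the total weight of the nodes of $P$ strictly between $a$ and $b$.

\begin{definition}[Near node]
A node $z$ of $B$ is \emph{$\sigma$-near} $P$ if it lies on $P$, or if there are \emph{anchors} $a,b\in P$, both within distance $\sigma$ of $z$, such that $a\prec z\prec b$ and
\[
V(a,z)+w(z)+V(z,b)\ge w_P(a,b)-\sigma.
\]
To \emph{reroute} $P$ through $z$ is to replace its part between the anchors by a heaviest chain through $z$. If $z$ lies on $P$, then both anchors are $z$ itself and nothing changes.
\end{definition}

Rerouting decreases the inner weight by at most $\sigma$. Reroutings through nodes that are more than $2\sigma$ apart affect disjoint parts of $P$, so they can be performed together.

Let $P_0$ be a route with inner weight $V(B)$. Let $N_0$ be the set of nodes that are $h_0^3$-near $P_0$. Then $N_0\subseteq\Lambda(B,h_0)$, so $N_0$ has mass at most $1$. Let $\nu_i$ be the mass of $N_0$ in column $i$, and define
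\[
F=\sum_{i=1}^K\sqrt{h_0\nu_i}.
\]
By the Cauchy--Schwarz inequality, $F\le1$. We show that $R_1$ is accurate if $F\le1-c$ and that $R_2$ is accurate otherwise.

\begin{lemma}\label{lem:uneven}
Suppose that $F\le1-c$. There is an event of probability $1-O(h_0)$, determined by the labels, which together with $\cE$ implies $R_1\ge V(B)-1$.
\end{lemma}

\begin{proof}
We build a route $\Pi$ in stages $j=1,\dots,J$. Each piece of $\Pi$ is either \emph{open} or \emph{closed}. We also maintain a route $P_j$ that contains all nodes of $\Pi$ at the start of stage $j$. Initially, $P_1=P_0$, and $\Pi$ has the single open piece $B$.

\emph{Stage $j$.} Let $N_j$ be the set of nodes that are $h_j^3$-near $P_j$. Consider the nodes of $Z_j\cap N_j$ whose positions lie inside open pieces. Choose a maximal set of them that are at distance at least $h_j^2$ from each other and from the nodes of $\Pi$. Add these nodes to $\Pi$, and reroute $P_j$ through them to get $P_{j+1}$. No earlier node of $\Pi$ is removed, since $h_j^3<h_j^2$. Among the parts into which the open pieces are cut, close those of length at most $h_j$.

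A piece closed in stage $j$ has length at least $h_j^2$, so $E_j$ is defined on it. Stage $j$ performs at most $h_j^{-2}$ reroutings, which lose weight at most $h_j$ in total. So every $P_j$ has inner weight at least $V(B)-2h_1$. It follows that $N_j\subseteq\Lambda(B,h_0)$ and that the final route $\Pi$ has regret at most $2h_1$.

After stage $j$, there are at most $1/h_j$ open pieces. The \emph{$j$-core} of such a piece is the part of its interval at distance more than $2h_j^2$ from both of its ends.

\begin{claim}\label{clm:core}
With probability $1-O(h_0)$, for every $j\in\{1,\dots,J\}$, the nodes of $N_j$ in the $j$-cores have mass at most $h_j$.
\end{claim}

\begin{proof}
Cut the interval of $B$ into $h_j^{-2}$ cells of length $h_j^2$. The set $N_j$ depends only on the labels of earlier stages. We apply Lemma~\ref{lem:filter}(a), fact ($*$), and a union bound over all cells and stages. With probability $1-O(h_0)$, no set is reset, and every cell in which the $j$-eligible nodes of $N_j$ have mass at least $h_j^3$ contains a node of $Z_j\cap N_j$.

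A cell that meets a $j$-core lies inside an open piece, at distance more than $h_j^2$ from its ends. All its nodes are $j$-eligible, and by the maximality in stage $j$, it contains no node of $Z_j\cap N_j$. So its part of $N_j$ has mass less than $h_j^3$. Summing over the cells proves the claim.
\end{proof}

\begin{claim}\label{clm:near}
Let $B'=(u,v)$ be closed in stage $j+1$. If $j=0$, or if $u$ and $v$ lie in the same $j$-core, then $\Lambda(B',4h_j^4)\subseteq N_j$.
\end{claim}

\begin{proof}
If $u$ was added in stage $j+1$, let $a$ be its left anchor on $P_{j+1}$. Otherwise, let $a=u$. Define $b$ in the same way from the right anchor of $v$. The routes $P_j$ and $P_{j+1}$ coincide from $a$ to $b$. For $j=0$ they are equal, and for $j\ge1$ they differ only within distance $h_j^3$ of the nodes added in stage $j$.

Between $a$ and $b$, the route $P_{j+2}$ differs from $P_{j+1}$ by at most two reroutings. Let $z\in\Lambda(B',4h_j^4)$. Replace the part of $P_{j+2}$ between $u$ and $v$ by a heaviest chain through $z$. This shows that
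\[
V(a,z)+w(z)+V(z,b)\ \ge\ w_{P_j}(a,b)-2h_{j+1}^3-4h_j^4\ \ge\ w_{P_j}(a,b)-h_j^3 .
\]
Both $a$ and $b$ are within distance $h_{j+1}+h_{j+1}^3\le h_j^3$ of $z$. Hence $z\in N_j$.
\end{proof}

We now apply Lemma~\ref{lem:piece} to the final route $\Pi$, using $E_{j+1}$ and $r_0=h_j^4$ for the pieces closed in stage $j+1$. There are at most $h_{j+1}^{-2}$ such pieces, and each has length at most $h_{j+1}=h_j^{16}$. So the last two terms of $\tau$ add up to at most $8h_j^4/\theta_{j+1}^2+h_{j+1}\le h_j$ over these pieces. We bound the sum of the first terms using the Cauchy--Schwarz inequality.

\emph{Stage $1$.} By Claim~\ref{clm:near}, the pieces contained in column $i$ satisfy $\sum\sqrt{\ell\mu}\le\sqrt{h_0\nu_i}$. The pieces that cross a column boundary have total length at most $Kh_1$, so for them $\sum\sqrt{\ell\mu}\le\sqrt{Kh_1}$. Since $\theta_1=1-c$, the first terms add up to at most
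\[
\frac{F+\sqrt{Kh_1}}{\sqrt{1-c}}\le\sqrt{1-c}+h_0 .
\]

\emph{Stage $j+1$, for $j\ge1$.} For the pieces inside $j$-cores, Claims~\ref{clm:core} and~\ref{clm:near} give $\sum\mu\le h_j$. The other pieces have total length at most $2(2h_j^2+h_{j+1})/h_j\le6h_j$. So the first terms add up to at most $(\sqrt{h_j}+\sqrt{6h_j})/\sqrt{\theta_{j+1}}\le h_j^{1/3}$.

In particular, $\tau\le2$ for every closed piece, so Lemma~\ref{lem:piece} applies. The total error on the closed pieces is at most $\sqrt{1-c}+O(h_0)$.

\emph{Pieces that remain open.} On these we use $E\ge0$ and give up the nodes of $P_{J+1}$ that they contain. Such a node in a $J$-core lies on $P_J$, and hence in $N_J$. By Claim~\ref{clm:core}, there are at most $h_JM$ of them. There are at most $4h_J|B|$ such nodes outside the cores, because a chain has at most one node at each position. By~\eqref{eq:range}, the total weight given up is at most $5h_JL\le5h_J^{1-\beta}\le h_0$.

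Comparing the value of $\Pi$ in the definition of $R_1$ with the inner weight of $P_{J+1}$, we conclude that $V(B)-R_1\le\sqrt{1-c}+O(h_0)\le1$.
\end{proof}

\begin{lemma}\label{lem:even}
Suppose that $F>1-c$. There is an event of probability at least $0.98$, determined by the labels, which together with $\cE$ implies $R_2\ge V(B)-1$.
\end{lemma}

\begin{proof}
We first show that most guides exist and lie in $N_0$. We have $\sum_i\nu_i\ge F^2\ge1-2c$ and
\[
\sum_i\big(\sqrt{h_0}-\sqrt{\nu_i}\big)^2\le2-2F\le2c .
\]
So at most $8cK$ columns have $\nu_i<h_0/4$. Call the other columns \emph{rich}. Since $N_0\subseteq\Lambda(B,4t_0)$, Lemma~\ref{lem:filter}(b) shows that the $0$-survivors outside $N_0$ have mass at most
\[
t_0^{3/2}+h_0^4-(1-2c)\le3c .
\]

Consider a rich column with an even index. All its nodes are $0$-eligible. By Lemma~\ref{lem:filter}(a), its $0$-survivors in $N_0$ have mass at least $h_0/5$. The $0$-survivor with the smallest $0$-label in this column is uniformly distributed among the $0$-survivors of the column. So the probability that it is outside $N_0$ is at most $5K$ times the mass of the column's $0$-survivors outside $N_0$. By ($*$), its label is almost certainly at most $h_0^{-4}/M$.

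Call an index $i\in\{1,\dots,m-1\}$ \emph{bad} if $g_i$ does not exist or lies outside $N_0$. Ignoring a reset, the expected number of bad indices is at most $8cK+15cK+cK$. With probability at least $0.98$, there is no reset and there are at most $2400cK$ bad indices. Assume this.

The guides with indices that are not bad are at distance at least $h_0$ from each other and from $p$ and $q$. Rerouting $P_0$ through all of them shows that they form a route $\Pi$ with regret at most $Kh_0^3$. All but $O(cK)$ of the $m$ possible links are pieces of $\Pi$. The pieces of $\Pi$ that are not links have total length $O(c)$.

Apply Lemma~\ref{lem:piece} to $\Pi$ with $r_0=1/2$. For a piece $B'$, put $x=\sqrt{\ell\mu}$. Then $\sum\mu\le1$ and $\sum x\le1$, where the sums are over the pieces of $\Pi$. The lemma gives
\[
V(B')-E_0(B')\le(1+c/2)x+y,\qquad\text{and, for links,}\qquad V(B')-E_+(B')\le(1-\xi/3)x+y,
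\]
where $y=O(\ell^2+h_0^3)$. Every piece has length $O(c)$ and every link has length $O(h_0)$, so $\sum y=O(c^2)$. The two bounds differ by at most $cx$.

For a link $B'=B_i$, the definition of $d_i$ gives
\begin{align*}
V(B')-E_0(B')-d_i&\le\max\{V(B')-E_+(B'),\ V(B')-E_0(B')-\phi\}\\
&\le(1-\xi/3)x+y+\max\{0,\ cx-\phi\}.
\end{align*}
The last term is at most $c^2x^2/\phi=c^{3/2}\ell\mu/h_0\le3c^{3/2}\mu$. So these terms add up to at most $3c^{3/2}$.

For a piece that is not a link, the error is at most $(1-\xi/3)x+y+cx$. By the Cauchy--Schwarz inequality, the terms $cx$ of these pieces add up to $c\cdot O(\sqrt c)$.

Finally, the penalty of $\Pi$ in the definition of $R_2$ is $\phi\cdot O(cK)=O(c^{3/2})$. By $\cE$, the term $\hat d-c^2$ is at least the sum of the corrections of the links on $\Pi$, minus $2c^2$. Altogether,
\[
V(B)-R_2\le1-\xi/3+O(c^{3/2}).
\]
The hidden constant does not depend on $A$. Since $\xi=Ac^{3/2}$, the right side is at most $1$ for a large enough absolute constant $A$.
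\end{proof}

By Lemmas~\ref{lem:sound}, \ref{lem:filter}, \ref{lem:uneven} and~\ref{lem:even}, the output is $L$-correct with probability at least $0.96-O(h_0)\ge9/10$. This completes the proofs of Lemma~\ref{lem:sketch} and Theorem~\ref{thm:main}.

\section{Tolerant and Erasure-Resilient Testers}\label{sec:app}

\begin{proof}[Proof of Theorem~\ref{thm:line}]
Let $g=\lceil4k/\eps\rceil$. If $n\le g$, we read all of $f$. Otherwise, we build a layered poset. Its nodes of weight $1$ are the consistent sets $T$ of size $k-1$ with $\max T-\min T\le g$. The position of $T$ is $\min T$. Every other set of this size and span, including a set with an erased point, is an isolated node of weight $0$. The breadth is at most $g^{k-2}$.

For distinct consistent $T$ and $T'$, put $T\prec T'$ if $T\cup T'$ is consistent, $T$ consists of its $k-1$ smallest elements, and $T'$ consists of its $k-1$ largest elements. A query to a node is simulated by $k-1$ queries to $f$.

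Suppose that $T\prec T'\prec T''$. In $U=T\cup T'\cup T''$, the set $T\cup T'$ is an initial segment and $T'\cup T''$ is a final segment. These segments share the $k-1$ elements of $T'$, so any $k$ successive elements of $U$ lie in one of them. Hence $U$ is consistent, and $T\prec T''$. Thus $\prec$ is transitive. By the same argument and induction, the union of any chain is consistent. Its size is at least the number of nodes in the chain.

Conversely, let $S$ be consistent. The sets formed by $k-1$ successive elements of $S$ have total span at most $kn$. So all but $kn/g$ of them are nodes, and these nodes form a chain. Therefore, the maximum weight of a chain is within $k+kn/g\le\eps n/2$ of the largest size of a consistent set.

We estimate this weight within $\eps n/4$ using Theorem~\ref{thm:main}, amplified by taking a median. We estimate $|\cN|$ within $\eps n/4$ from $O(1/\eps^2)$ uniform samples, and we output the difference.
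\end{proof}

Theorem~\ref{thm:line} handles erasures and errors simultaneously. Suppose that at most an $\alpha$ fraction of the values is erased. We can distinguish $\dist(f,\cP)\le\eps_1|\cN|$ from $\dist(f,\cP)\ge\eps_2|\cN|$ by estimating both $\dist(f,\cP)$ and $|\cN|$ with $\eps=(1-\alpha)(\eps_2-\eps_1)/5$. This works for all $\alpha<1$ and all $\eps_1<\eps_2$.

\begin{proof}[Proof of Theorem~\ref{thm:bp}]
The nodes at position $i$ are the transitions of the $i$th step that lie on some accepting path. There are at most $2W^2$ of them. Put $y\prec z$ if $z$ can be reached from $y$ in the program. A transition has weight $1$ if its label agrees with the input bit that it reads, and weight $0$ otherwise. Every chain extends to an accepting path. Hence the maximum weight of a chain is $n$ minus the distance to the language, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Limitations of Nonadaptive Estimators}\label{sec:lb}

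The following lemma uses hidden scales, following Newman and Varma~\cite{NV21}, together with the counting idea of Ben-Eliezer, Canonne, Letzter and Waingarten~\cite{BCLW}. We give a proof because we need the bound when $k$ is proportional to $\log n$.

\begin{lemma}\label{lem:lb}
Let $n=2^{H+1}$, let $G=\lfloor H/20\rfloor-1$, and let $1\le k\le G$. Every nonadaptive algorithm that estimates the LIS within $8^{-k-1}n$ with probability at least $2/3$ makes at least $\frac14\binom Gk$ queries.
\end{lemma}

\begin{proof}
Group the array into $2^H$ consecutive pairs, and view the pairs as the leaves of a complete binary tree of height $H$. Choose a uniformly random $k$-subset $T$ of the heights $\{20,40,\dots,20G\}$. Assign disjoint ranges of values to the leaves as follows. At a vertex whose height is in $T$, the values in the left subtree exceed those in the right subtree. At every other vertex, the values in the right subtree are larger.

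Each vertex also gets a bit. The children of a vertex whose height is not in $T$ copy its bit. The children of a vertex whose height is in $T$ get a uniformly random pair of bits whose parity is its bit. A leaf lists its two values in increasing order if its bit is $1$, and in decreasing order otherwise.

\emph{The LIS reveals the bit of the root.} Fix $T$. For a subtree of a given height, let $\Delta$ be the expected LIS given root bit $1$ minus the expected LIS given root bit $0$. Let $\sigma$ be the larger of the two conditional standard deviations. At the leaves, $\Delta=1$ and $\sigma=0$.

At a height not in $T$, the LIS is the sum of the values of the children. So $\Delta$ doubles and $\sigma$ is multiplied by $\sqrt2$. At a height in $T$, the LIS is the maximum of the values of the children. If they were equal to their conditional means, the new gap would be $\Delta/2$ and the new standard deviation at most $\Delta/2$. The deviations from the means change the maximum by a random variable with $L_2$ norm at most $2\sigma$. So if $\sigma\le\Delta/100$, the new parameters satisfy $\Delta'\ge\Delta/2-4\sigma\ge\Delta/4$ and $\sigma'\le\Delta$. The next $19$ heights are not in $T$, and they restore $\sigma\le\Delta/100$.

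At the root, we therefore have $\Delta\ge8^{-k}n/2$ and $\sigma\le\Delta/100$. By Chebyshev's inequality, a correct algorithm distinguishes the two root bits with advantage at least $1/4$.

\emph{Few queries reveal nothing.} Fix the query set. For each vertex $v$, define a family $\cF_v$ of sets of heights. For a leaf, $\cF_v=\{\emptyset\}$ if the leaf is queried, and $\cF_v=\emptyset$ otherwise. For a vertex of height $t$ with children $u$ and $u'$, let
\[
\cF_v=\cF_u\cup\cF_{u'}\cup\{S\cup\{t\} : S\in\cF_u\cap\cF_{u'}\}.
\]
Then $|\cF_v|=|\cF_u|+|\cF_{u'}|$, so $|\cF_{\rm root}|$ is at most the number of queries.

We claim that if $v$ has height $t$ and $T\cap[t]\notin\cF_v$, then the distribution of the answers below $v$ does not depend on the bit of $v$. This is clear for a leaf. If $t\notin T$, the induction hypothesis applies to both children. If $t\in T$, it applies to at least one child, and the bit of the other child is uniform regardless of the bit of $v$. This proves the claim. So the advantage of the algorithm is at most $\Pr[T\in\cF_{\rm root}]\le|\cF_{\rm root}|/\binom Gk$.
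\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Take $k=\lfloor G/(2\cdot8^C)\rfloor$ and $\eps=8^{-k-1}$. Since $\binom Gk\ge(2\cdot8^C)^k$, Lemma~\ref{lem:lb} gives $g(n)\ge2^k/(4\cdot8^C)$. For large $n$, this is at least $n^{\gamma}$ with $\gamma=8^{-C}/50$.
\end{proof}

\section{Conclusions and Open Problems}

On the line, the properties for which Dixit et al.\ tolerate erasures can also be tested in the presence of errors, with polynomial dependence on the accuracy and an overhead of $n^\gamma$. The proof uses only the structure of a heaviest chain problem with few nodes at each position. Two questions remain.

\begin{itemize}
\item Can an \emph{adaptive} algorithm estimate the LIS within $\eps n$ using $\operatorname{poly}(\log n,1/\eps)$ queries? Our results do not settle this. By Theorem~\ref{thm:lb}, adaptivity would be essential.
\item What is the best exponent of $1/\eps$ for a given $\gamma$? For nonadaptive algorithms, we show that it lies between $\Omega(\log(1/\gamma))$ and $O(\gamma^{-3}\log(1/\gamma))$.
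\end{itemize}

\end{document}
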